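\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{problem}{Problem}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\dv{{\rm div}\,}
\def\db{\bar\partial}

\begin{document}

\title{\Large Eigenvalues of periodic elliptic operators in cylinders}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction and main results}

In this paper we study the absolute continuity problem for periodic elliptic operators,
and solve this problem in the negative for cylinders and waveguides.

Let $N$ be a torus or a bounded Euclidean domain with smooth boundary. On the
$n$-dimensional cylinder ${\cal C}=N\times\R^d$ consider the operator
\begin{equation}
L=(-i\nabla+\alpha)\cdot G\,(-i\nabla+\alpha)+V,
\label{operator}
\end{equation}
where $G$ is a real symmetric positive definite matrix and $\alpha$ and $V$ are
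real. It is called periodic if its coefficients are invariant under a lattice
of translations of $\R^d$, acting trivially on $N$. The spectrum of a periodic
operator is absolutely continuous unless the operator has an eigenvalue, and it
is a long-standing question whether eigenvalues can occur when the coefficients
are smooth (see \cite{K1,K2}). We show that they can.

\begin{theorem}
Let $d\geq1$ and $n\geq3\lceil d/2\rceil$. There is an operator
(\ref{operator}) with real-analytic coefficients on the torus $T^n$ whose lift
to $T^{n-d}\times\R^d$ has an eigenvalue of infinite multiplicity. One of the
corresponding eigenfunctions meets the inequality
\begin{equation}
|u(\theta,w)|\leq Ce^{-c|w|^2},\qquad \theta\in T^{n-d},\ w\in\R^d,
\label{decay}
\end{equation}
with $c>0$. If $n>3\lceil d/2\rceil$, then $L$ can be chosen in either of the
following forms:

1) $L=-\dv G\nabla$;

2) $L$ is the Laplace--Beltrami operator of a real-analytic metric on $T^n$.
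\end{theorem}

The first cases are $T^2\times\R$ and $T^1\times\R^2$ for the operators
(\ref{operator}), and $T^3\times\R$ and $T^2\times\R^2$ for Laplace--Beltrami
operators.

In dimension two absolute continuity is known for variable $G$, both in the
plane \cite{Morame,BS} and in periodic strips \cite{SW,SS}. In higher
dimensions it is known under additional assumptions, such as a constant or
product metric \cite{Thomas,Sobolev,KF} or a reflection symmetry
\cite{Friedlander}.

Two kinds of counterexamples were known. Filonov \cite{Filonov} constructed an
operator $-\dv G\nabla$ with a compactly supported eigenfunction. His matrix
$G$ is H\"older continuous and, by unique continuation, cannot be Lipschitz.
Kobayashi, Ono and Sunada \cite{KOS} found eigenvalues on abelian coverings of
twisted circle bundles, where they come from the nonzero curvature of the
bundle. To the best of our knowledge, no example with smooth coefficients was
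known on a covering of a torus or in a straight Euclidean cylinder.

For Euclidean cylinders we prove the following statement.

\begin{theorem}
Let ${\cal C}$ be one of the following domains:

1) $\Omega\times\R\subset\R^n$, where $n\geq5$ and $\Omega\subset\R^{n-1}$ is
a suitable bounded smooth domain with closure diffeomorphic to
$T^{n-2}\times[0,1]$;

2) $B^k\times\R^2$, where $B^k$ is the unit ball in $\R^k$ and $k\geq4$.

Then there is a periodic positive definite real matrix $G$, smooth up to the
boundary, such that $-\dv G\nabla$ has eigenvalues of infinite multiplicity
both for the Dirichlet and for the Neumann condition.
\end{theorem}

The proofs also give two corollaries.

\begin{corollary}
For every $n\geq4$ there are a real-analytic periodic operator $-\dv G\nabla$
in $\R^n$ and a number $\lambda>0$ such that the equation
$-\dv G\nabla u=\lambda u$ has a nonzero Bloch solution for every quasimomentum
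from a two-dimensional complex plane spanned by vectors of the dual lattice.
\end{corollary}

\begin{corollary}
There is a real-analytic metric on $S^3\times T^2$ such that the
Laplace--Beltrami operator on the universal covering has an eigenvalue.
\end{corollary}

We do not settle the problem in the whole space $\R^n$, that is, for $d=n$.
Corollary 1 shows that the standard approach to it cannot work in an arbitrarily
prescribed direction (see Section 2).

Our construction is related to the trapping of geodesics in the suspensions of
Bolsinov and Taimanov \cite{BT}. On the cylinder that covers the
suspension of a toric automorphism, the monodromy moves the conserved momenta,
and this traps almost all geodesics in layers. The quantum counterpart of a
trapped geodesic is a square integrable eigenfunction. The coefficients of the
corresponding operator are periodic only up to the monodromy. We
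then look for combinations of non-invariant quantities that are invariant.
Here they become the coefficients of a new, truly periodic operator.

\section{Periodic operators and suspensions}

This section collects the standard facts that we use. For Floquet theory we
refer to \cite{K1,K2}.

A) {\sl Operators in cylinders.}

A periodic operator $L$ is uniformly elliptic, and we define its self-adjoint
realization by the quadratic form. For $L=-\dv G\nabla$ the Neumann condition
means $\nu\cdot G\nabla u=0$, where $\nu$ is the normal to the boundary. All
solutions below are smooth and decay rapidly together with their derivatives.
Hence they lie in the domain of $L$ as soon as they satisfy the boundary
condition.

Every eigenvalue of $L$ has infinite multiplicity. Indeed, the lattice
translates of an eigenfunction are eigenfunctions of the same norm and tend
weakly to zero, which is impossible in a finite-dimensional space.

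\begin{lemma}
\label{normal}
Let $H$ be a formally self-adjoint second order operator on a torus whose
principal symbol is $p\cdot Gp$, with $G$ real and positive definite. Then $H$
has the form (\ref{operator}). If the coefficients of $H$ are real-analytic,
then so are $\alpha$ and $V$.
\end{lemma}

{\sl Proof.} The operator $H+\dv G\nabla$ is formally self-adjoint and has
order at most one. Comparing it with its adjoint, we see that it equals
$$
-2i\,W\cdot\nabla-i\,\dv W+V_0
$$
with real $W$ and $V_0$. Put $\alpha=G^{-1}W$ and
$V=V_0-\alpha\cdot G\alpha$. This proves the lemma.

B) {\sl Bloch solutions.}

Let $L$ be periodic in $\R^n$. A Bloch solution with quasimomentum $k\in\C^n$
is a solution of $Lu=\lambda u$ of the form $e^{ik\cdot X}v(X)$ with periodic
$v$. The method of Thomas \cite{Thomas} excludes an eigenvalue $\lambda$ by
finding a quasimomentum $k+i\tau e$, with $e$ a fixed direction and $\tau$
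large, for which there is no such solution. For the operator of Corollary 1
there are Bloch solutions for all $\tau$ whenever $k$ and $e$ lie in the
distinguished plane.

C) {\sl The suspension and its trapped geodesics.}

Let $t,y\in\R/2\pi\Z$ and $z\in\R$. The metric
$$
ds^2=dz^2+dy^2+(dt+z\,dy)^2
$$
on $T^2\times\R$ is invariant under the map $(t,y,z)\to(t-y,y,z+1)$. It descends
to the suspension of a unipotent automorphism of $T^2$. This is the case of the
construction of \cite{BT} that was first studied by Butler \cite{Butler}. The
Hamiltonian of the geodesic flow is
$$
\frac12\left(p_z^2+(p_y-zp_t)^2+p_t^2\right).
$$
The momenta $p_y$ and $p_t$ are conserved. Therefore a unit speed geodesic with
$p_t\neq0$ stays in the layer $|p_y-zp_t|\leq1$.

On the functions $e^{it}f(y,z)$ the Laplace--Beltrami operator acts as
$$
-\partial_z^2+(-i\partial_y-z)^2+1 .
$$
Its ground states, which form the lowest Landau level, are
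\begin{equation}
f_\kappa(y,z)=\exp\left(i\kappa y-\frac{(z-\kappa)^2}{2}\right),
\qquad\kappa\in\Z.
\label{ladder}
\end{equation}
The function $f_\kappa$ is concentrated near the layer with $p_t=1$,
$p_y=\kappa$, and the monodromy shifts these functions:
\begin{equation}
f_\kappa(y,z+1)=e^{iy}f_{\kappa-1}(y,z).
\label{shift}
\end{equation}
Put $\db=\partial_z+i\partial_y$. For every $\kappa\in\C$ the function
(\ref{ladder}) satisfies (\ref{shift}) and the equation
\begin{equation}
\db f=-zf.
\label{landau}
\end{equation}
If $y$ ranges over $\R$, then (\ref{landau}) also has the solution
\begin{equation}
f_*(y,z)=\exp\left(-\frac{y^2+z^2}{4}+\frac{iyz}{2}\right).
\label{gauss}
\end{equation}

\section{The construction of a periodic first order system}

From now on a function of $(y,z)$ is called periodic if it has the period $2\pi$
in $y$ and the period $1$ in $z$. Equation (\ref{landau}) is not periodic, and
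our first aim is to embed it into a periodic system.

To cancel the factor $e^{iy}$ in (\ref{shift}), we sum a Gaussian over an orbit
of the monodromy. Put
$$
s_1(y,z)=\sum_{j\in\Z}e^{-4(z-j)^2-ijy},\qquad
s_2(y,z)=s_1\left(y,z-\frac12\right),
$$
and $s=(s_1,s_2)^\top$. This vector function is real-analytic and
$2\pi$-periodic in $y$, and
\begin{equation}
s(y,z+1)=e^{-iy}s(y,z).
\label{dual}
\end{equation}
By (\ref{dual}), $s$ is bounded and its derivatives grow at most polynomially
in $z$.

\begin{lemma}
\label{nozeros}
The inequality $|s|>1/2$ holds everywhere.
\end{lemma}

{\sl Proof.} Let $|z-j_0|\leq1/4$ with $j_0\in\Z$. The term with $j=j_0$ in the
series for $s_1$ has modulus at least $e^{-1/4}>0.77$. The moduli of the other
terms add up to at most
$$
2\sum_{l\geq0}e^{-4(3/4+l)^2}\leq\frac{2e^{-9/4}}{1-e^{-10}}<0.22 .
$$
Hence $|s_1|>1/2$. For the remaining values of $z$ the same argument gives
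$|s_2|>1/2$. This proves the lemma.

Now put
$$
r=(r_1,r_2)^\top=\db s-zs,\qquad \Phi=\frac{r\,s^*}{|s|^2},
$$
where $s^*$ is the conjugate row, so that $\Phi$ is a $2\times2$ matrix.

\begin{lemma}
\label{system}
1) The vector $r$ satisfies (\ref{dual}), and the matrix $\Phi$ is
real-analytic and periodic.

2) If $f$ solves (\ref{landau}), then $\psi=fs$ satisfies
$$
\db\psi=fr=\Phi\psi .
$$
\end{lemma}

{\sl Proof.} Since $\db e^{-iy}=e^{-iy}$, we have
$$
r(y,z+1)=\db(e^{-iy}s)-(z+1)e^{-iy}s=e^{-iy}(\db s-zs)=e^{-iy}r(y,z).
$$
The factors $e^{-iy}$ and $e^{iy}$ cancel in $rs^*$, and $|s|^2$ is periodic and
positive. This gives the first statement. For the second one,
$$
\db(fs)=f\,(\db s-zs)=fr,\qquad \Phi s=r.
$$
This proves the lemma.

Periodic first order systems with solutions of this form, a Landau state times a
fixed vector function, are known from the chiral model of twisted bilayer
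graphene \cite{TKV}. What we have to do is to pass from a system to a scalar
self-adjoint operator of the second order.

\section{Proof of Theorem 1 for $n=3$}

We encode the two components of $\psi$ as two Fourier modes in a new variable
$x\in\R/2\pi\Z$. Put
$$
Y=s_1e^{ix}+s_2e^{-ix},\qquad R=r_1e^{ix}+r_2e^{-ix}.
$$
The function $Y$ has zeros, but $Y$ and $Y_x$ have no common zeros, because
\begin{equation}
|Y|^2+|Y_x|^2=2|s|^2>0 .
\label{frame}
\end{equation}
Define
$$
K=\frac{R\,\overline{Y_x}}{2|s|^2},\qquad
\beta=\frac{R\,\overline{Y}}{2|s|^2}.
$$
Under the shift $z\to z+1$ each of $Y$, $Y_x$ and $R$ is multiplied by
$e^{-iy}$. Therefore $K$ and $\beta$ are real-analytic complex functions on the
torus $T^3$ with the coordinates $x,y,z$. By (\ref{frame}),
\begin{equation}
KY_x+\beta Y=R.
\label{bezout}
\end{equation}

Introduce the following operators on $T^3$:
\begin{equation}
D=\db-K\partial_x-\beta,\qquad H=D^*D-\partial_x^2 ,
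\label{H}
\end{equation}
where $D^*$ is the formal adjoint of $D$ with respect to $dx\,dy\,dz$.

\begin{lemma}
\label{main}
The operator $H$ has the form (\ref{operator}) with real-analytic coefficients.
For every solution $f$ of (\ref{landau}), the function $u=Yf$ satisfies $Hu=u$.
\end{lemma}

{\sl Proof.} The operator $H$ is formally self-adjoint. Its principal symbol at
a real covector $(p_x,p_y,p_z)$ equals
$$
|p_z+ip_y-Kp_x|^2+p_x^2=
(p_z-p_x\,{\rm Re}\,K)^2+(p_y-p_x\,{\rm Im}\,K)^2+p_x^2 .
$$
This is a real positive definite quadratic form, so Lemma \ref{normal} applies.

By Lemma \ref{system} we have $\db u=Rf$. Since $f$ does not depend on $x$,
formula (\ref{bezout}) gives
$$
Ku_x+\beta u=(KY_x+\beta Y)f=Rf .
$$
Hence $Du=0$. Finally, $-u_{xx}=u$ because $-Y_{xx}=Y$. This proves the lemma.

Take $f=f_0$. Then $u=Yf_0$ is a nonzero function on $T^2\times\R$, and
$|u|\leq Ce^{-z^2/2}$. Now take $f=f_*$. Then $u=Yf_*$ is a nonzero function on
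$T^1\times\R^2$, and $|u|\leq Ce^{-(y^2+z^2)/4}$. In both cases the derivatives
of $u$ satisfy the same bound up to a polynomial factor, and $u$ is an
eigenfunction with the eigenvalue $1$.

This proves Theorem 1 for $n=3$, where $d=1$ or $d=2$.

\section{Proof of Theorem 1 for $n\geq4$}

Let $m=\lceil d/2\rceil$. On $T^{3m}\times T^{n-3m}$ take the sum of $m$ copies
of $H$, acting in separate triples of variables, and of the flat Laplacian of
$T^{n-3m}$. This operator has the form (\ref{operator}).

Take the product of $m$ copies of $Yf_*$, one in each triple of variables. If $d$
is odd, replace the last copy by $Yf_0$. We obtain an eigenfunction on
$T^{n-d}\times\R^d$ with the eigenvalue $m$, and it satisfies (\ref{decay}).
This proves the first statement of the theorem.

Now let $n>3m$. Take the operator (\ref{operator}) just constructed in dimension
$n-1$, and its eigenfunction $u$. We remove $\alpha$ and $V$ by the
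Kaluza--Klein construction. Add a variable $t\in\R/2\pi\Z$, choose a constant
$c_0\geq0$ with $V+c_0>0$, and put
\begin{equation}
\widetilde L=-(\nabla+\alpha\partial_t)\cdot G\,(\nabla+\alpha\partial_t)
-(V+c_0)\,\partial_t^2 .
\label{lift}
\end{equation}
The coefficients do not depend on $t$. Hence
$\widetilde L=-\dv\widetilde G\nabla$ on $T^n$, where $\widetilde G$ is the
matrix of the positive definite form
$$
(p+\alpha p_t)\cdot G\,(p+\alpha p_t)+(V+c_0)p_t^2 .
$$
Moreover,
$$
\widetilde L(e^{it}u)=e^{it}(L+c_0)u=(m+c_0)\,e^{it}u .
$$
This proves statement 1).

Statement 2) follows from the next lemma, applied to $J=\partial_t$ and to the
function $e^{it}u$.

\begin{lemma}
\label{beltrami}
Let $Q$ be a closed manifold of dimension $n\geq4$ with a volume form $\mu$ and a
positive definite quadratic form $G$ on $T^*Q$. Let $J$ be a nowhere vanishing
vector field preserving $\mu$ and $G$, and let all these data be real-analytic.
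Suppose that a function $u$ on a covering of $Q$ satisfies
$$
-{\rm div}_\mu(G\,du)=\lambda_0u,\qquad Ju=iu .
$$
Then for every sufficiently large $\lambda$ there is a real-analytic metric $g$
on $Q$ such that $-\Delta_gu=\lambda u$.
\end{lemma}

{\sl Proof.} We take determinants in coordinates in which $\mu$ is the Lebesgue
measure. Put $\delta=\det G$ and $\tau=G^{-1}(J,J)>0$. For a positive
$J$-invariant function $U$ on $Q$ put
$$
G_U=G+U\,J\otimes J,\qquad
h=(\det G_U)^{1/(n-2)}=\big(\delta(1+\tau U)\big)^{1/(n-2)} .
$$
Define $g$ by $g^{-1}=G_U/h$. Then $\det g^{-1}=h^{-2}$, so the volume form of $g$
is $h\mu$, and
$$
-\Delta_gu=-\frac1h\,{\rm div}_\mu(G_U\,du)
=\frac{\lambda_0u-UJ^2u}{h}=\frac{\lambda_0+U}{h}\,u .
$$
It remains to solve, at every point of $Q$, the equation
$$
F(U)=\lambda_0+U-\lambda\big(\delta(1+\tau U)\big)^{1/(n-2)}=0 .
$$
For large $\lambda$ we have $F(0)<0$ everywhere on $Q$. The function $F$ is
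convex and tends to $+\infty$, because $n\geq4$. Therefore it has exactly one
positive root, and this root is simple. By the implicit function theorem the root
is a real-analytic function on $Q$. It is $J$-invariant because $\delta$ and
$\tau$ are. This proves the lemma.

The function $h$ is bounded above and below by positive constants, so $u$ is
square integrable for $g$ if it is so for $\mu$. This finishes the proof of
Theorem 1.

Let us derive Corollary 1. For $(\kappa,\omega)\in\C^2$ put
$$
u_{\kappa,\omega}=Y\sum_{j\in\Z}e^{ij\omega}f_{\kappa+j}.
$$
The series converges locally uniformly together with its derivatives. Its sum is
$e^{i\kappa y}$ times a Fourier series in $y$ with nonzero coefficients, so
$u_{\kappa,\omega}\not\equiv0$. By Lemma \ref{main},
$Hu_{\kappa,\omega}=u_{\kappa,\omega}$.

The function $u_{\kappa,\omega}$ is periodic in $x$, and it is multiplied by
$e^{2\pi i\kappa}$ under the shift $y\to y+2\pi$. By (\ref{shift}) and
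(\ref{dual}), it is multiplied by $e^{i\omega}$ under the shift $z\to z+1$. Hence
$e^{it}u_{\kappa,\omega}$ is a Bloch solution for the operator (\ref{lift}) with
$m=1$. Its quasimomentum is $\kappa\,dy+\omega\,dz$, and the spectral parameter
is $1+c_0$. This establishes Corollary 1.

\section{Proof of Theorem 2}

1) By Theorem 1, there is a periodic operator $L_0=-\dv G_0\nabla$ on
$T^{n-2}\times\R$ with an eigenfunction $u$.

Embed $T^{n-2}$ into $\R^{n-1}$ as a smooth hypersurface. In the normal
coordinates $(\theta,\rho)$ near it, the Lebesgue measure is
$q(\theta,\rho)\,d\theta\,d\rho$ with $q>0$. Replace $\rho$ by
$$
\sigma=\int_0^\rho q(\theta,\rho')\,d\rho' .
$$
For small $\varepsilon$ we obtain a volume preserving diffeomorphism of
$T^{n-2}\times[0,\varepsilon]$ onto the closure of a bounded smooth domain
$\Omega\subset\R^{n-1}$.

The operator $L_0-\partial_\sigma^2$ has the Dirichlet eigenfunction
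$u\sin(\pi\sigma/\varepsilon)$ and the Neumann eigenfunction $u$. A volume
preserving change of variables preserves the divergence form of an operator and
both boundary conditions. Our change does not involve the axial variable, so it
also preserves periodicity. This proves the theorem for $\Omega\times\R$.

2) Write the points of $\R^k=\C^2\times\R^{k-4}$ as $\xi=(\xi_1,\xi_2,\xi')$. For
$\psi\in\C^2$ put $\ell_\psi(\xi)=\psi_1\xi_1+\psi_2\xi_2$.

For a skew-Hermitian $2\times2$ matrix $P$, let $K_P$ be the real vector field on
$\R^k$ which generates the rotations $e^{\sigma P^\top}$, $\sigma\in\R$, of the
factor $\C^2$. These fields are divergence free and tangent to the spheres
$|\xi|={\rm const}$, and
$$
K_P\,\ell_\psi=\ell_{P\psi},\qquad [K_P,K_{P'}]=K_{[P,P']} .
$$
The field $J=K_{iE}$, where $E$ is the unit matrix, commutes with all of them,
and $J\ell_\psi=i\ell_\psi$.

Decompose the matrix of Lemma \ref{system} as $\Phi=P_1+iP_2$, where $P_1$ and
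$P_2$ are periodic and skew-Hermitian. Put
$$
X_1=\partial_z-K_{P_1},\qquad X_2=\partial_y-K_{P_2}.
$$
Then $[X_1,X_2]=K_S$ with $S=\partial_yP_1-\partial_zP_2+[P_1,P_2]$. Define
\begin{equation}
L=-X_1^2-X_2^2-K_SJ-C\Delta_\xi ,
\label{ball}
\end{equation}
where the constant $C$ is greater than the maximum of $|K_S|\,|J|$ for
$|\xi|\leq1$.

All the vector fields in (\ref{ball}) are divergence free, and $K_S$ commutes
with $J$. Hence $L=-\dv G\nabla$ with
$$
G=X_1\otimes X_1+X_2\otimes X_2+\frac12(K_S\otimes J+J\otimes K_S)+CE_\xi ,
$$
where $E_\xi$ is the unit matrix in the variables $\xi$. This matrix is real and
periodic, and it is positive definite by the choice of $C$. On the boundary
$G\nu=C\nu$, so the Neumann condition for $L$ is the usual one.

Separation of variables in the ball gives a number $\lambda_1>0$ and a smooth
radial function $\varphi\not\equiv0$ such that
$$
-\Delta_\xi(\varphi\ell)=\lambda_1\varphi\ell
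$$
for every linear function $\ell$, and $\varphi\ell$ satisfies the Dirichlet
condition. The same holds for the Neumann condition, with another pair
$(\lambda_1,\varphi)$. Put
$$
u=\varphi(\xi)\,\ell_{\psi(y,z)}(\xi),\qquad \psi=f_*s .
$$
By Lemma \ref{system},
$$
(X_1+iX_2)u=\varphi\,\ell_{\db\psi-\Phi\psi}=0 .
$$
Applying $X_1-iX_2$ and using $Ju=iu$, we obtain
$$
(X_1^2+X_2^2)u=-iK_Su=-K_SJu .
$$
Therefore $Lu=C\lambda_1u$. The function $u$ is nonzero, satisfies the boundary
condition, and has Gaussian decay in $(y,z)$. This finishes the proof of
Theorem 2.

Now replace the ball by the unit sphere $S^3\subset\C^2$, the operator
$\Delta_\xi$ by the Laplacian of this sphere, and $\varphi$ by $1$. The same
computation gives $Lu=3Cu$ on $S^3\times\R^2$. The field $J$ does not vanish on
$S^3$, and it preserves $G$ and the product volume form. Hence
Lemma \ref{beltrami} applies to $Q=S^3\times T^2$, and this establishes
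Corollary 2.

\section{Some remarks and open problems}

The use of complex quasimomenta to exclude eigenvalues goes back to Thomas
\cite{Thomas}, who treated the Schr\"odinger operator. Sobolev \cite{Sobolev}
extended this method to magnetic potentials. In dimension two, a variable metric
is reduced to a conformally flat one by isothermal coordinates
\cite{Morame,BS}. In higher dimensions there is no such reduction. Theorem 1
shows that for cylinders the obstacle is real, since the statement itself fails.

The factorization $D^*D$, with $D$ of Cauchy--Riemann type, is the classical way
to find ground states in a magnetic field \cite{AC,DN}. There the flux of the
field is nonzero. The operator (\ref{H}) has a periodic magnetic potential and
hence zero flux. The step that removes the flux is formula (\ref{bezout}): a
derivative in one additional variable lets us pass through the zeros of $Y$.

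Our eigenfunctions are periodic in this additional variable, so they are not
square integrable in $\R^n$. The problem in the whole space (see \cite{K2}) is
therefore not decided by our examples.

\begin{problem}
Can a periodic operator (\ref{operator}) with smooth coefficients in $\R^n$,
$n\geq3$, have an eigenvalue?
\end{problem}

By Theorem 1, a proof that it cannot must use more than the equation on one
prescribed cylinder $T^{n-1}\times\R$.

To obtain real coefficients we had to add one more variable. Our examples also
need a variable matrix $G$, so they say nothing about the Euclidean Laplacian in
a periodic domain. This leaves two questions.

\begin{problem}
Is there a smooth metric on $T^3$ whose Laplace--Beltrami operator has an
eigenvalue on $T^2\times\R$?
\end{problem}

\begin{problem}
Can the Euclidean Dirichlet Laplacian in a connected smooth periodic tube in
$\R^n$, $n\geq3$, have an eigenvalue?
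\end{problem}

A unipotent monodromy makes the momenta grow linearly, and this leads to the
Gaussian decay (\ref{decay}). For the hyperbolic suspensions of \cite{BT} the
momenta grow exponentially. The eigenfunctions on the covering cylinder are then
given by modified Mathieu functions \cite{BDV}, which decay double exponentially.
Krymskii, Logunov and Pagano \cite{KLP} obtained the same rate in a straight
cylinder, with non-periodic coefficients.

\begin{problem}
Can a periodic operator with smooth coefficients on $T^{n-1}\times\R$ have an
eigenfunction with double exponential decay?
\end{problem}

\end{document}
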